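\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\MinCSP}{MinCSP}
\DeclareMathOperator{\VCSP}{VCSP}
\DeclareMathOperator{\Opt}{Opt}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\LP}{LP}
\newcommand{\sA}{\mathbb A}
\newcommand{\sB}{\mathbb B}
\newcommand{\sC}{\mathbb C}
\newcommand{\sD}{\mathbb D}
\newcommand{\sS}{\mathbb S}
\newcommand{\NAE}{\mathrm{NAE}}
\newcommand{\cU}{\mathcal U}
\newcommand{\tu}[1]{\mathbf{#1}}

\title[A dichotomy for infinite-domain MinCSPs]{No room for disagreement:\\ a complexity dichotomy for infinite-domain MinCSPs}
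\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem of violating as few as possible of a given list of constraints over an infinite template. We prove that for every $\omega$-categorical template this problem is either solved exactly by a linear program of polynomial size, or NP-hard, even to approximate. The same holds for every finite set of rational-valued cost functions with an oligomorphic automorphism group. No homogeneity, finite boundedness or Ramsey property is assumed.

In particular, the optimisation version of every problem in the scope of the Bodirsky--Pinsker conjecture is in P or NP-complete. The theorem extends the dichotomy of Thapper and \v Zivn\'y to infinite domains and confirms the finite-valued case of a conjecture of Bodirsky, Semani\v sinov\'a and Lutz. It also gives a dichotomy for the resilience of all unions of conjunctive queries under bag semantics. The Bodirsky--Pinsker conjecture itself, which concerns decision problems, remains open.
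\end{abstract}

\maketitle

\section{Introduction}

Bodirsky and Pinsker~\cite{BP} classified the complexity of satisfiability problems about graphs, and Mottet, Nagy and Pinsker~\cite{MNP} extended the classification to hypergraphs. Let $\mathcal K$ be a class of finite $\ell$-uniform hypergraphs and $\Psi$ a finite set of quantifier-free formulas. An instance of $\ell$-Hypergraph-SAT$(\Psi,\mathcal K)$ is a list of constraints, each a formula from $\Psi$ applied to some variables. The question is whether the variables can be mapped to a member of $\mathcal K$ so that all constraints hold. If $\mathcal K$ is an amalgamation class, this is the constraint satisfaction problem $\CSP(\sB)$ of an $\omega$-categorical structure $\sB$.

As a direction for further work, \cite{MNP} proposes the optimisation version $\MinCSP(\sB)$, in which one minimises the number of violated constraints. A constraint may be listed several times. We prove a dichotomy for this problem, for hypergraphs and for all other $\omega$-categorical templates. The next example shows the one obstacle to tractability.

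\begin{example}\label{ex:order}
The problem $\CSP(\mathbb Q;<)$ is in P, but $\MinCSP(\mathbb Q;<)$ is the feedback arc set problem. Take the constraints $y<x'$ and $y'<x$ twice each, and $x<y$ and $x'<y'$ once each. In every optimal injective assignment, exactly one of the pairs $(x,y)$ and $(x',y')$ is increasing, and both cases occur. The two pairs are forced to \emph{disagree}.
\end{example}

\begin{theorem}\label{thm:min}
Let $\sB$ be an $\omega$-categorical structure with a finite relational signature. Then $\MinCSP(\sB)$ is in P or NP-hard. In the hard case it has no polynomial-time approximation scheme, unless $\mathrm P=\mathrm{NP}$. If $\sB$ is a first-order reduct of a finitely bounded homogeneous structure, then $\MinCSP(\sB)$ is in P or NP-complete.
\end{theorem}

This covers the optimisation version of $\ell$-Hypergraph-SAT$(\Psi,\mathcal K)$ for all $\ell$, all $\Psi$ and all amalgamation classes $\mathcal K$.

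\subsection{Connection to valued constraint satisfaction problems}

We work with \emph{valued structures} $\sA$, which have finitely many cost functions $A^r\to\mathbb Q$. In the problem $\VCSP(\sA)$, a given weighted sum of cost functions is to be minimised. All costs in this article are finite. The problem $\MinCSP(\sB)$ is the case of costs $0$ and $1$.

The set of optimal assignments of an instance is a relation on $A$. Let $\Opt(\sA)$ be the relational structure with all these relations. Write $\NAE$ for the set $\{0,1\}$ with the ternary not-all-equal relation.

\begin{theorem}\label{thm:main}
Let $\sA$ be a valued structure with an oligomorphic automorphism group. Precisely one of the following applies.
\begin{enumerate}
\item $\Opt(\sA)$ does not pp-construct $\NAE$. Then the linear program of Section~\ref{sect:algo} computes the optimum of every instance, and $\VCSP(\sA)$ is in P.
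\item $\Opt(\sA)$ pp-constructs $\NAE$. Then for some $\varepsilon>0$, given an instance of total weight $w$ and a number $u$, it is NP-hard to distinguish whether the optimum is at most $u$ or at least $u+\varepsilon w$.
\end{enumerate}
\end{theorem}

By~\cite{BOP}, the second case applies if, and only if, the polymorphism clone of $\Opt(\sA)$ has a uniformly continuous minion homomorphism to the clone of projections. So the border has the form predicted for decision problems.

\subsection{Related work on constraint satisfaction problems}

Finite-domain CSPs are in P or NP-complete~\cite{Bulatov,Zhuk}. Bodirsky and Pinsker conjectured the same for first-order reducts of finitely bounded homogeneous structures~\cite{BPP}. The restriction to this class matters: $\omega$-categorical CSPs in general have no such dichotomy~\cite{BG}, and neither do those with stable templates~\cite{BBHS}. Theorem~\ref{thm:min} shows that optimisation behaves differently.

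For finite domains, the dichotomy in Theorem~\ref{thm:main} is due to Thapper and \v Zivn\'y~\cite{TZ}. Bodirsky, Semani\v sinov\'a and Lutz~\cite{BSL} developed the theory of valued structures with oligomorphic automorphism groups. They conjectured that, over reducts of finitely bounded homogeneous structures, the absence of a pp-construction of a hard Boolean problem implies tractability. Their pp-constructions may use the relations of $\Opt(\sA)$, so Theorem~\ref{thm:main} confirms this conjecture whenever all costs are finite.

The earlier infinite-domain classifications known to us concern a fixed base structure, such as the pure set~\cite{OW} or $(\mathbb Q;<)$~\cite{BBS}. The latter also allows infinite costs, which we do not treat.

\subsection{Novelty of the methods and significance of the results}

The main difficulty with infinite templates is that polymorphisms need not act on orbits. It is usually addressed with Ramsey theory and canonical functions. We avoid polymorphisms altogether and argue with gadgets. A telescoping sum, which makes sense because costs are finite, shows that if no gadget forces two tuples to disagree, then ties between optimal solutions can always be broken by symmetric weights (Lemma~\ref{lem:unique}).

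This has two consequences. First, conditions on orbits have only finitely many minimal obstructions. A form of finite boundedness is thus a \emph{consequence} of tractability. Second, symmetric instances have optimal solutions that are symmetric up to orbits. The Herwig--Lascar theorem~\cite{HL} turns a solution of the linear program into such an instance, and so rounds it.

Several ideas have ancestors. Forced disagreement is a version for orbits of the Max-Cut condition in~\cite{HKP,TZ}, and isolating two values with unary functions comes from~\cite{TZ}. Orbits of tuples as values appear in~\cite{BM}. Our symmetric instance is modelled on the link between linear programming and symmetric operations~\cite{KTZ}. Blow-ups are used to remove algebraicity in~\cite{PRSS}. We do not use any finite-domain dichotomy theorem.

\subsection{Bonus track: resilience}

The \emph{resilience} of a database for a query is the least number of facts whose deletion makes the query false~\cite{FGIM}. Under \emph{bag semantics}, facts have multiplicities. Dichotomies were known for conjunctive queries without self-joins~\cite{MG} and for queries about digraphs~\cite{BS}. The general question motivated~\cite{BSL}.

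\begin{theorem}\label{thm:res}
For every union of Boolean conjunctive queries, the resilience problem under bag semantics, in which any fact may be deleted, is in P or NP-complete.
\end{theorem}

\subsection{Future work}

Allowing infinite costs in Theorem~\ref{thm:main}, for reducts of finitely bounded homogeneous structures, would include the Bodirsky--Pinsker conjecture. It would also cover resilience with relations that may not be deleted. We also leave open whether the border in Theorem~\ref{thm:main} is decidable for natural classes of finitely presented templates.

\subsection{Organisation of the present article}

Section~\ref{sect:prelim} fixes notation. Section~\ref{sect:algo} gives the algorithm and proves it correct. Section~\ref{sect:overview} derives the dichotomy from two propositions, which are proved in Sections~\ref{sect:cores} and~\ref{sect:hard}. Section~\ref{sect:res} treats resilience.

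\section{Preliminaries}\label{sect:prelim}

\subsection{Valued structures}

Domains are non-empty and at most countable. An \emph{instance} $I$ over $\sA$ consists of a finite set $V$ of variables and a formal sum of terms $w\cdot f(x_1,\dots,x_r)$. Here $w$ is a positive rational weight, $f$ is a cost function, and the variables need not be distinct. Every assignment $V\to A$ has a cost, and $\opt(I)$ is the least cost. Instances can be added and scaled. The problem $\VCSP(\sA)$ asks whether $\opt(I)\le u$ for given $I$ and $u$.

The group $\Aut(\sA)$ consists of the permutations that preserve all cost functions. We always assume that it is \emph{oligomorphic}, that is, it has finitely many orbits of $n$-tuples for every $n$. Then every instance takes finitely many values. Hence, for $M$ large enough, the optimal assignments of $M\cdot I+I'$ are those that minimise $I'$ among the optimal assignments of $I$. We denote such an instance by $I\gg I'$.

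\subsection{Basic model-theoretic definitions}

A relational structure is \emph{$\omega$-categorical} if its automorphism group is oligomorphic. A \emph{pp-formula} is an existentially quantified conjunction of atomic formulas, equalities included. A \emph{pp-power} of $\sB$ is a structure with domain $B^d$ whose relations are pp-definable in $\sB$. We say that $\sB$ \emph{pp-constructs} every structure that is homomorphically equivalent to one of its pp-powers. We use the following two results.

\begin{theorem}[Bodirsky~\cite{Bod}]\label{thm:core}
Every $\omega$-categorical structure with a countable relational signature is homomorphically equivalent to an $\omega$-categorical structure, its \emph{model-complete core}, in which every endomorphism is an embedding and every orbit of tuples is pp-definable.
\end{theorem}

A structure is \emph{$\mathcal F$-free} if no member of $\mathcal F$ has a homomorphism to it.

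\begin{theorem}[Herwig and Lascar~{\cite[Theorem 3.2]{HL}}]\label{thm:HL}
Let $\mathcal F$ be a finite set of finite structures in a finite relational signature. Let $\sS_0$ be a finite substructure of an $\mathcal F$-free structure to which all partial automorphisms of $\sS_0$ extend as automorphisms. Then $\sS_0$ is also a substructure of a \emph{finite} $\mathcal F$-free structure with this property.
\end{theorem}

\subsection{Injective cores}

Let $G$ be an oligomorphic permutation group on a set $C$. A \emph{type} is an orbit of injective tuples. A \emph{solution} of an instance is an \emph{injective} map from its variables to $C$, of any cost.

\begin{definition}\label{def:core}
An \emph{injective core} of $\sA$ is a valued structure $\sC$ in the same signature, with an oligomorphic group $G\le\Aut(\sC)$, such that the following hold.
\begin{itemize}
\item[(C1)] Some map $C\to A$ preserves the values of all cost functions, and every instance $I$ has a solution in $\sC$ of cost $\opt(I)$.
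\item[(C2)] For every type $t$ there are an instance and a tuple of its variables that has type $t$ in all optimal solutions.
\item[(C3)] The pointwise stabiliser of any finite set has only infinite orbits outside that set.
\end{itemize}
\end{definition}

We show in Section~\ref{sect:cores} that an injective core always exists. For the rest of this section, fix one.

\begin{lemma}\label{lem:glue}
\begin{enumerate}
\item \emph{(Duplication.)} For every map $h\colon V\to C$ with $V$ finite, there is an injective map $h'$ such that $h(\tu x)$ and $h'(\tu x)$ have the same type whenever $h(\tu x)$ is injective.
\item \emph{(Gluing.)} Let $I$ and $I'$ have exactly the entries of $\tu x$ as common variables. If solutions $h$ of $I$ and $h'$ of $I'$ give $\tu x$ the same type, then some solution of $I+I'$ restricts to $G$-translates of $h$ and of $h'$.
\end{enumerate}
\end{lemma}

\begin{proof}
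Suppose that $h(x)=h(y)=a$ for some $x\ne y$. By (C3), some $a'\notin h(V)$ lies in the orbit of $a$ under the pointwise stabiliser of $h(V)\setminus\{a\}$. Changing $h(x)$ to $a'$ keeps the type of every injectively mapped tuple and enlarges the image. Repeating this proves (1). For (2), translate $h'$ so that it agrees with $h$ on $\tu x$, and apply (1) to the union of the two maps.
\end{proof}

Let $\tu x$ be a tuple of $m$ distinct variables of $I$. For a type $t$ of length $m$, let $I_{\tu x}(t)$ be the least cost of a solution in which $\tu x$ has type $t$. Let $\cU_m$ be the set of all functions $I_{\tu x}$. By gluing, attaching a fresh copy of $I$ to another instance along a tuple $\tu y$ has the effect of adding $I_{\tu x}$, applied to the type of $\tu y$. We therefore allow terms $\psi(\tu y)$ with $\psi\in\cU_m$ in instances, and we ignore their auxiliary variables.

The set $\cU_m$ contains $0$ and is closed under sums and positive rational multiples. By (C2), every type $t$ is the unique minimiser of some $\phi_t\in\cU_m$. A \emph{condition} is a statement ``$\tu x$ has type $t$''. If some optimal solution of $I$ satisfies a set of conditions, we can \emph{impose} them by passing to $I\gg\sum\phi_t(\tu x)$.

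Two tuples $\tu x,\tu y$ of the same length, each consisting of distinct variables, are \emph{aligned} if $x_i=y_j$ implies $i=j$. Their \emph{overlap} is the set $\{i\mid x_i=y_i\}$.

\begin{definition}\label{def:gadget}
A \emph{disagreement gadget} is an instance with two distinct aligned tuples of variables such that, for some types $s\neq s'$, the pairs of types that these tuples take in optimal solutions are exactly $(s,s')$ and $(s',s)$.
\end{definition}

\section{Polynomial-Time Algorithms From Agreement}\label{sect:algo}

In this section, $\sC$ is an injective core of $\sA$ that has no disagreement gadget, and $k$ is the largest arity of a cost function.

Let $b\ge k$, and let $I$ be an instance with variables $V$. Order $V$ linearly and identify each subset with its increasing enumeration. The linear program $\LP_b(I)$ has, for every non-empty $U\subseteq V$ with $|U|\le b$, a probability distribution $\lambda_U$ on the types of length $|U|$. For $U'\subseteq U$, restriction of types must map $\lambda_U$ to $\lambda_{U'}$. The cost of a term depends only on the type of its set $U$ of variables. The objective is to minimise the sum, over all terms, of the expected cost under $\lambda_U$. For fixed $\sC$ and $b$, this program has polynomial size.

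\begin{theorem}\label{thm:algo}
There is $b$ such that the optimum of $\LP_b(I)$ equals $\opt(I)$ for all instances $I$.
\end{theorem}

\subsection{Uniqueness of optimal patterns}

\begin{lemma}\label{lem:two}
Let $\Lambda$ be a set of at least two types of length $m$. Then some $\psi\in\cU_m$ has exactly two minimisers on $\Lambda$.
\end{lemma}

\begin{proof}
Let $\Lambda'$ be minimal among the sets of minimisers on $\Lambda$, of functions in $\cU_m$, that have at least two elements. Such sets exist because $0\in\cU_m$. Then every function in $\cU_m$ with at least two minimisers on $\Lambda'$ is constant on $\Lambda'$; otherwise $\gg$ would produce a smaller set.

Fix $t\in\Lambda'$ and let $t'\in\Lambda'\setminus\{t\}$. The function $(1-\alpha)\phi_t+\alpha\phi_{t'}$ has the unique minimiser $t$ for $\alpha=0$, and $t'$ for $\alpha=1$. For some rational $\alpha\in(0,1)$ it therefore has at least two minimisers on $\Lambda'$, and is constant there. So $t'$ is the unique maximiser of $\phi_t$ on $\Lambda'$. As $t'$ was arbitrary, $|\Lambda'|=2$.
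\end{proof}

Given tuples $\tu x_1,\dots,\tu x_n$ of variables, the \emph{pattern} of a solution is the list of their types. The patterns of optimal solutions are called \emph{optimal}.

\begin{lemma}\label{lem:unique}
Let $\tu x_1,\dots,\tu x_n$ be distinct, pairwise aligned $m$-tuples of variables of an instance $I$. Suppose that
\begin{itemize}
\item[(a)] for all $i\ne j$, all types occurring in optimal patterns have the same restriction to the overlap of $\tu x_i$ and $\tu x_j$, and
\item[(b)] for every $\psi\in\cU_m$, the sum $\sum_i\psi(p_i)$ is the same for all optimal patterns $p$.
\end{itemize}
Then there is only one optimal pattern.
\end{lemma}

\begin{proof}
Suppose not. Choose two optimal patterns that differ on a smallest possible non-empty set $E$ of indices. By (b), applied to the functions $\phi_t$, we have $|E|\geq2$. Say $1,2\in E$. Impose the common types of the two patterns outside $E$. Now any two optimal patterns differ at \emph{all} indices in $E$, so an optimal pattern is determined by its first entry. By Lemma~\ref{lem:two}, after passing to $I\gg\psi(\tu x_1)$ for a suitable $\psi$, exactly two optimal patterns $p,q$ remain. We call the new instance $I$ again. It still satisfies (a) and (b).

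For a type $t$ occurring in $p$ or $q$, and for $e\in\{p_2,q_2\}$, let $F(t,e)$ be the least cost of a solution of $I$ in which $\tu x_1$ has type $t$ and $\tu x_2$ has type $e$. Such solutions exist by (a) and gluing. For $M$ large, $F(\cdot,e)$ agrees up to an additive constant with the function $(I+M\phi_e(\tu x_2))_{\tu x_1}\in\cU_m$. Hence (b) gives
\[
\sum_{i\in E}\Delta_i=0,\qquad\text{where}\quad
\Delta_i=F(p_i,p_2)+F(q_i,q_2)-F(p_i,q_2)-F(q_i,p_2).
\]
We have $F(p_1,p_2)=F(q_1,q_2)=\opt(I)$, while $F(p_1,q_2)$ and $F(q_1,p_2)$ are larger. So $\Delta_1<0$, and therefore $\Delta_i>0$ for some $i\in E$.

Take three disjoint copies $I',I'',I'''$ of $I$. Identify $\tu x_i'$ with $\tu x_1''$ and $\tu x_2'''$ with $\tu x_2''$, position by position. The tuples $\tu y=\tu x_2'$ and $\tu z=\tu x_2''$ can share only variables of $\tu x_i'=\tu x_1''$. They are thus aligned, and they are distinct because $\tu x_1''\neq\tu x_2''$.

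In the optimal solutions of $I'+I'''$, the types of $\tu y$ and $\tu z$ lie in $\{p_2,q_2\}$. Moreover, $\tu x_1''$ has type $p_i$ if $\tu y$ has type $p_2$, and type $q_i$ otherwise. Encode the types of $\tu y$ and $\tu z$ by $\beta,\beta'\in\{0,1\}$. By gluing, for given $\beta,\beta'$ the least cost of $I''$ among these solutions is the corresponding value of $F$. As a function of $(\beta,\beta')$, this value equals
\[
\tfrac12\Delta_i\cdot[\beta=\beta']+(\text{an affine function of }\beta,\beta').
\]
The non-constant affine part is cancelled by a non-negative combination $L$ of $\phi_{p_2}$ and $\phi_{q_2}$, applied to $\tu y$ and $\tu z$. Then $(I'+I''')\gg(I''+L)$ is a disagreement gadget, a contradiction.
\end{proof}

Hypothesis (b) can be enforced symmetrically. Fix $\psi_1,\dots,\psi_r\in\cU_m$ that span the linear span of $\cU_m$. To \emph{break ties} on $\tu x_1,\dots,\tu x_n$ means to minimise, among the optimal solutions, first $\sum_i\psi_1(\tu x_i)$, then $\sum_i\psi_2(\tu x_i)$, and so on. This is done with $\gg$, and afterwards (b) holds.

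\subsection{Bounded obstructions}

A set of conditions is \emph{satisfiable} if some injective map to $C$ satisfies all of them.

\begin{lemma}\label{lem:bounded}
There is $b\ge k$ such that every finite unsatisfiable set of conditions of length at most $k$ has an unsatisfiable subset involving at most $b$ variables.
\end{lemma}

\begin{proof}
Suppose that there are arbitrarily large minimal unsatisfiable sets $\Sigma$. A large one contains many conditions with the same type $t$, of some length $m$. By minimality, $t$ is not the only type of length $m$.

Regard the tuples of these conditions as sets of pairs (position, variable). The sunflower lemma gives many tuples such that any two agree in exactly the same set $P$ of positions. For each position outside $P$, a given variable occurs there in at most one of these tuples. So each of them fails to be aligned with at most $m^2$ others. We thus obtain pairwise aligned tuples $\tu x_1,\dots,\tu x_n$ with common overlap $P$, where $n$ is as large as we wish.

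Let $\Sigma_0$ consist of the conditions of $\Sigma$ other than these $n$, together with the condition that the common subtuple at $P$ has type $t|_P$. Call a pattern \emph{feasible} if it comes from a map satisfying $\Sigma_0$. Its \emph{support} is the set of indices at which it differs from $t$. Since $\Sigma$ is minimal unsatisfiable and $n\geq2$, no feasible pattern has empty support, and every singleton is the support of a feasible pattern.

Let $\rho\ge1$ be the integer part of the ratio between the largest and the smallest of the numbers $\phi_t(t')-\phi_t(t)$ with $t'\ne t$. It does not depend on $n$. Colour each $Y\subseteq\{1,\dots,n\}$ with $|Y|\le\rho$ by the set of words that feasible patterns with support $Y$ spell on $Y$, read in increasing order. For $n$ large, Ramsey's theorem gives a set $Z$ of size $\rho+1$ such that any two subsets of $Z$ of the same size, at most $\rho$, have the same colour.

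Start from the instance without terms. Impose $\Sigma_0$ and the type $t$ on all $\tu x_i$ with $i\notin Z$. Then minimise $\sum_{i\in Z}\phi_t(\tu x_i)$, and finally break ties on the $\tu x_i$ with $i\in Z$. Since supports of size one are available, an optimal pattern has a support $Y\subseteq Z$ with $1\le|Y|\le\rho$. Move its entries, in order, to another subset of $Z$ of the same size. The result is feasible and has the same multiset of types, so it is a second optimal pattern. But $\Sigma_0$ ensures (a) and tie-breaking ensures (b), which contradicts Lemma~\ref{lem:unique}.
\end{proof}

Fix $b$ as in Lemma~\ref{lem:bounded}.

\begin{lemma}\label{lem:sample}
There are a finite set $S$, a map $g\colon S\to C$, and a rational probability distribution $\mu_t$ on $S^m$ for every type $t$ of length $m\le b$, with the following properties.
\begin{enumerate}
\item Restriction to any non-empty set $P$ of positions maps $\mu_t$ to $\mu_{t|_P}$.
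\item If $m\le k$, then $g$ maps every tuple in the support of $\mu_t$ to a tuple of type $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite set $S_0\subseteq C$ that contains a tuple $\tu a_t$ of every type $t$ of length at most $b$. View $C$ as a structure with one relation for each type of length at most $|S_0|$. Then every partial automorphism of the substructure $\sS_0$ on $S_0$ extends to an element of $G$.

Let $\mathcal F$ consist of the structures with at most $b$ elements that use only relations of arity at most $k$ and have no homomorphism to $C$. Then $C$ is $\mathcal F$-free. Let $\sS$ be the finite structure given by Theorem~\ref{thm:HL}.

Read the tuples of $\sS$ in relations of arity at most $k$ as conditions. On any set of at most $b$ elements, they admit a homomorphism to $C$. So these tuples are injective, and by duplication the conditions on any such set are satisfiable. Lemma~\ref{lem:bounded} gives a map $g$ that satisfies all of them.

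Let $\mu_t$ be uniform on the $\Aut(\sS)$-orbit of $\tu a_t$. Then (2) holds. The tuples $\tu a_t|_P$ and $\tu a_{t|_P}$ are related by a partial automorphism of $\sS_0$, so they lie in the same $\Aut(\sS)$-orbit. This gives (1).
\end{proof}

\subsection{Correctness of the algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
An optimal solution of $I$ gives a feasible point of $\LP_b(I)$ of value $\opt(I)$. Conversely, let $(\lambda_U)$ be a rational feasible point of value $v$. We find a solution of $I$ of cost at most $v$.

\emph{A symmetric instance.} Put $\mu_U=\sum_t\lambda_U(t)\mu_t$, a distribution on $S^U$. These distributions are compatible with restriction. Let $N$ be a common denominator of all their values. Let $\Omega_U$ be the set of sequences in $(S^U)^N$ in which every $\tu a\in S^U$ occurs exactly $N\mu_U(\tu a)$ times. The group $\mathrm{Sym}(N)$ acts transitively on $\Omega_U$, and restriction maps $\Omega_U$ to $\Omega_{U'}$ for $U'\subseteq U$.

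The instance $\widetilde I$ has the variables $(x,\omega)$ with $x\in V$ and $\omega\in\Omega_{\{x\}}$. Each $\omega\in\Omega_U$ defines the tuple $((x,\omega|_{\{x\}}))_{x\in U}$, which we call a \emph{lift} of $U$. The lifts of $U$ are distinct and pairwise aligned. For every term of $I$, with variable set $U$, we put a copy on each lift of $U$ and divide its weight by $|\Omega_U|$. Then $\mathrm{Sym}(N)$ acts on $\widetilde I$ by symmetries, transitively on the lifts of each $U$.

Map $(x,\omega)$ to $g(\omega_1)$, where $\omega_1$ is the first entry of $\omega$. The first entry of a uniformly random element of $\Omega_U$ has distribution $\mu_U$. By Lemma~\ref{lem:sample}, this assignment has cost exactly $v$. Hence $\opt(\widetilde I)\le v$.

\emph{Making the types constant.} Go through the sets $U$ with $|U|\le k$ in order of increasing size, and break ties on the lifts of $U$. Each step preserves the symmetry and only shrinks the set of optimal solutions. We claim that after the step for $U$ there is a type $t_U$ that every lift of $U$ has in every optimal solution.

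Indeed, the overlap of two distinct lifts of $U$ corresponds to a proper subset $U'$ of $U$. If $U'$ is non-empty, then all lifts of $U$ have the type $t_{U'}$ on it, by induction. So Lemma~\ref{lem:unique} applies, and the optimal pattern on the lifts of $U$ is unique. A unique pattern is invariant under $\mathrm{Sym}(N)$, so it is constant.

\emph{Returning to $I$.} We now have a solution $\widetilde h$ of $\widetilde I$, of cost at most $v$, in which all lifts of $U$ have type $t_U$ whenever $|U|\le k$. Consider the conditions ``$U$ has type $t_U$'' on $V$. Every set of at most $b$ variables has a lift, and $\widetilde h$ on this lift satisfies the conditions within that set. By Lemma~\ref{lem:bounded}, some solution of $I$ satisfies all conditions. Its cost equals that of $\widetilde h$.
\end{proof}

\section{Overview of the proof of Theorem~\ref{thm:main}}\label{sect:overview}

The remaining ingredients are the following.

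\begin{proposition}\label{prop:core}
Every valued structure with an oligomorphic automorphism group has an injective core.
\end{proposition}

\begin{proposition}\label{prop:hard}
If an injective core of $\sA$ has a disagreement gadget, then $\Opt(\sA)$ pp-constructs $\NAE$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Opt(\sA)$ does not pp-construct $\NAE$, then the two propositions give an injective core without disagreement gadgets, and Theorem~\ref{thm:algo} applies.

Otherwise, let $\sD$ be a pp-power that is homomorphically equivalent to $\NAE$, with its relation defined by a pp-formula $\theta$. By the PCP theorem~\cite{ALMSS}, for some $\varepsilon_0>0$ it is NP-hard to distinguish satisfiable instances of $\CSP(\NAE)$ from those in which every assignment violates at least a fraction $\varepsilon_0$ of the clauses.

Given an instance $\Phi$ with $n$ clauses, take a copy of $\theta$ for each clause and identify variables according to the equalities. Every remaining atom says that a tuple is an optimal assignment of one of finitely many fixed instances. Let $I$ be the sum of these instances, applied to the respective tuples, and let $u$ be the sum of their optima. The total weight of $I$ is $O(n)$.

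If $\Phi$ is satisfiable, then $\opt(I)=u$. Every violated atom adds at least some fixed $\gamma>0$ to the cost. So an assignment of cost less than $u+\gamma\varepsilon_0n$ violates fewer than $\varepsilon_0n$ atoms. Composing it with a homomorphism $\sD\to\NAE$ gives an assignment of $\Phi$ that violates fewer than $\varepsilon_0n$ clauses.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
Apply Theorem~\ref{thm:main} to the cost functions that are $0$ on a relation of $\sB$ and $1$ outside it. The hard instances above use finitely many different weights, so after scaling they can be written by repeating constraints. Their optimum is at most their total weight, so the additive gap excludes an approximation scheme. If $\sB$ is a reduct of a finitely bounded homogeneous structure, then the problem is in NP: guess the equalities between the variables and the substructure induced on their values.
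\end{proof}

\section{Model-Complete Cores and Injective Solutions}\label{sect:cores}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Give a tuple over $A\times\mathbb N$ the cost of the tuple of its first coordinates. Let $\sB$ be the relational structure on $A\times\mathbb N$ that has the relation $\ne$ and, for every instance $I$, the relation $R_I$ of all assignments of cost $\opt(I)$. It is preserved by $\Aut(\sA)\times\mathrm{Sym}(\mathbb N)$ and hence $\omega$-categorical.

Let $\sB'$ be its model-complete core, with homomorphisms $e\colon\sB'\to\sB$ and $f\colon\sB\to\sB'$. Since $f\circ e$ is an embedding, so is $e$. We may thus regard $\sB'$ as a substructure of $\sB$. Let $C$ be its domain, let $\sC$ be given by the restricted cost functions, and let $G=\Aut(\sB')$.

\emph{(C1).} The first projection preserves costs. An optimal assignment of $I$ in $A$ becomes an injective tuple in $R_I$ if we give the variables distinct second coordinates. Its image under $f$ is an injective tuple in $R_I$ over $C$.

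\emph{(C2).} Let $t$ be a type, defined in $\sB'$ by a pp-formula with free variables $\tu x$. Eliminate the equalities by identifying variables. No two free variables are identified, since $t$ consists of injective tuples. Let $I$ be the instance, on all variables of the formula, obtained by summing $I'(\tu z)$ over the atoms $R_{I'}(\tu z)$.

The formula is satisfiable, so $\opt(I)$ is the sum of the optima of the summands. An optimal solution of $I$ therefore satisfies all atoms $R_{I'}(\tu z)$. Being injective, it also satisfies the atoms with $\neq$. So it gives $\tu x$ the type $t$.

\emph{The group $G$ preserves costs.} Let $t$, $I$ and $\tu x$ be as above. Let $\tau$ be a term whose variables, possibly repeated, are among $\tu x$. All optimal solutions of $I\gg\tau$ give the same value to $\tau$. These solutions form a non-empty $G$-invariant set, since $R_{I\gg\tau}$ is a relation of $\sB'$. Their restrictions to $\tu x$ therefore exhaust $t$, and $\tau$ is constant on $t$.

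\emph{(C3).} Let $(\tu a,a)$ be an injective tuple. Let $I$ and $(\tu x,x)$ witness (C2) for its type. Take $n$ copies of $I$ that share only the variables $\tu x$. Their sum has optimum $n\cdot\opt(I)$, as we can use the same assignment in $A$ for each copy. By (C1), this optimum is attained by an injective map. After a translation, we get $n$ distinct elements in the orbit of $a$ under the stabiliser of $\tu a$.
\end{proof}

\section{The NP-hard case}\label{sect:hard}

We prove Proposition~\ref{prop:hard}. Let $I_0$ be a disagreement gadget with types $s,s'$. After permuting positions, its two tuples are $(\tu c,\tu x)$ and $(\tu c,\tu y)$. Here $\tu c,\tu x,\tu y$ are pairwise disjoint, $\tu x$ and $\tu y$ have length $m\geq1$, and $\tu c$ may be empty. All optimal solutions give $\tu c$ the same type. Fix a tuple $c$ of this type, with pointwise stabiliser $G_c$. An assignment is \emph{based} if it maps $\tu c$ to $c$.

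\subsection{Wires}

Let $X_s=\{a\in C^m\mid(c,a)\in s\}$, and define $X_{s'}$ likewise. Both sets are $G_c$-orbits. Let $H$ be the set of values of $(\tu x,\tu y)$ in based optimal solutions of $I_0$. Every element of $X_s$ has an $H$-successor, all such successors lie in $X_{s'}$, and the same holds with $s$ and $s'$ exchanged.

Let $\sim$ be the transitive closure of the reflexive relation ``having a common $H$-successor''. It is a $G_c$-invariant equivalence relation, and no class meets both $X_s$ and $X_{s'}$. Every class contains tuples disjoint from any given finite set: by gluing, we find arbitrarily many pairwise disjoint tuples that share an $H$-successor with a given one.

As $G_c$ is oligomorphic, there is $r\ge1$ such that any two equivalent tuples are joined by a zigzag of exactly $2r$ edges of $H$. Let $W$ be the corresponding chain of $2r$ copies of $I_0$, all sharing $\tu c$. Call its two end tuples $\tu x$ and $\tu y$. We distinguish two cases.
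\begin{itemize}
\item \emph{Case 1: $X_s$ and $X_{s'}$ are single classes.} Put $X=X_s\cup X_{s'}$.
\item \emph{Case 2: one of them, say $X_s$, contains at least two classes.} Put $X=X_s$, and add the term $\phi_s(\tu c,\tu x)$ to $W$.
\end{itemize}
We call $W$ a \emph{wire}. Its optimal solutions give $\tu c$ the type of $c$. The based ones restrict on $(\tu x,\tu y)$ to exactly the pairs of disjoint, equivalent tuples in $X$. To see that every such pair occurs, take a zigzag between the two tuples and apply duplication.

Let $D=X/{\sim}$. Let $I$ be an instance with pairwise disjoint tuples $\tu c,\tu x_1,\dots,\tu x_n$, each consisting of distinct variables, where the $\tu x_i$ have length $m$. For $K_1,\dots,K_n\in D$, let $\overline I(K_1,\dots,K_n)$ be the least cost of a based solution that maps each $\tu x_i$ into $K_i$. This is a $G_c$-invariant function $D^n\to\mathbb Q$ with finitely many values. A \emph{class instance} is a positive combination of such functions, applied to variables that range over $D$. Variables may be repeated, and each must occur in some term. We have two basic tools.
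\begin{itemize}
\item The function $d(K,K')=\overline W(K,K')+\overline W(K',K)-2\opt(W)$ is symmetric. It is zero for $K=K'$ and positive otherwise.
\item Every $G_c$-orbit in $D^n$ is the set of minimisers of some $\overline I$. Indeed, choose disjoint representatives $a_1,\dots,a_n$ for a member of the orbit, and take $\phi_t$ for the type $t$ of $(c,a_1,\dots,a_n)$.
\end{itemize}

\subsection{A not-all-equal gadget on the classes}

\begin{lemma}\label{lem:nae}
There are classes $K_0,\dots,K_n$ with $K_0\neq K_1$, and a class instance $J$ whose variables include $\tu u=(u_0,\dots,u_n)$ and $z_1,z_2,z_3$, with the following properties. In all optimal assignments of $J$, the tuple $\tu u$ lies in the $G_c$-orbit of $(K_0,\dots,K_n)$. In those with $\tu u=(K_0,\dots,K_n)$, the values of $(z_1,z_2,z_3)$ are exactly the non-constant triples over $\{K_0,K_1\}$.
\end{lemma}

\begin{proof}
We build $J$ in stages, using $\gg$. The first stage puts $\tu u$ in the required orbit. By invariance, it then suffices to consider $\tu u=(K_0,\dots,K_n)$.

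We shall arrange that each $z_h$, for $h\in\{1,2,3\}$, has a value $K_{\beta_h}$, where the bits $\beta_h$ are arbitrary. For each pair $h<h'$, we shall also find a term of value
\begin{equation}\label{eq:super}
\gamma\cdot[\beta_h=\beta_{h'}]+(\text{an affine function of }\beta_h,\beta_{h'}),
\end{equation}
with a fixed $\gamma>0$. This suffices. The terms $d(z_h,u_0)$ and $d(z_h,u_1)$ are positive multiples of $\beta_h$ and $1-\beta_h$, so they can cancel the affine parts. The last stage then minimises the number of pairs with $\beta_h=\beta_{h'}$.

In Case 1, let $n=1$ and $D=\{K_0,K_1\}$. The function $\overline{I_0}$ is minimal exactly at $(K_0,K_1)$ and $(K_1,K_0)$. So $\overline{I_0}(z_h,z_{h'})$ has the form~\eqref{eq:super}.

In Case 2, the group $G_c$ is transitive on $D$. Let $\delta$ be the least positive value of $d$, and let $O$ be the orbit of a pair at which it is attained. Choose $n$ with $n\delta>\max d$. By transitivity, there are $K_0,\dots,K_n$ with $(K_i,K_{i+1})\in O$ for all $i<n$. For $0\le i,j<n$, put
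\[
\Delta_{ij}=d(K_i,K_j)+d(K_{i+1},K_{j+1})-d(K_i,K_{j+1})-d(K_{i+1},K_j).
\]
The sum of all $\Delta_{ij}$ telescopes to $-2d(K_0,K_n)$, whereas $\sum_i\Delta_{ii}=-2n\delta$ is smaller. So $\Delta_{ij}>0$ for some $i,j$.

For each $h$, introduce variables $z_h^0=z_h,z_h^1,\dots,z_h^{n-1}$, and add the following stages.
\begin{enumerate}
\item Require $(z_h^l,z_h^{l+1})\in O$ for $l<n-1$.
\item Minimise the sum of the terms $d(z_h^l,u_l)+d(z_h^l,u_{l+1})$. Such a term equals $\delta$ if $z_h^l\in\{K_l,K_{l+1}\}$, and is at least $2\delta$ otherwise.
\item Minimise the sum of the terms $d(z_h^l,u_{l+1})+d(z_h^{l+1},u_{l+1})$ for $l<n-1$. Such a term equals $\delta$ if $(z_h^l,z_h^{l+1})$ is $(K_l,K_{l+1})$ or $(K_{l+1},K_{l+2})$. It equals $2\delta$ at $(K_l,K_{l+2})$. The pair $(K_{l+1},K_{l+1})$ is not in $O$.
\end{enumerate}
The assignments that remain are exactly those with $z_h^l=K_{l+\beta_h}$ for all $l$, where $\beta_h\in\{0,1\}$ is arbitrary. The term $d(z_h^i,z_{h'}^j)$ has the form~\eqref{eq:super}, with $\gamma=\Delta_{ij}/2$.
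\end{proof}

\subsection{The pp-construction}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
We translate a class instance $J$ into an instance $J^*$ over $\sA$. It has one tuple $\tu c$ and, for every variable $z$ of $J$, an $m$-tuple $\tu z$. For every term $w\cdot\overline I(z_1,\dots,z_p)$, it has a fresh copy of $I$ with weight $w$. It also has fresh wires, each with a large weight $M$, from the tuple $\tu x_i$ of this copy to $\tu z_i$, for $i=1,\dots,p$. All these \emph{pieces} share $\tu c$. Let $m_J$ be $M\cdot\opt(W)$ times the number of wires. We make two observations.

(i) Every assignment $\kappa$ of $J$ gives a based assignment of $J^*$ in $C$ in which all wires are optimal and each copy of $I$ attains the value of $\overline I$ under $\kappa$. First choose suitable solutions of the copies of $I$. Then choose for each $z$ a member of $\kappa(z)$ disjoint from all values chosen so far, and fill in the wires. The cost is $m_J$ plus the cost of $\kappa$.

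(ii) Consider an assignment of $J^*$ in $C$ that is injective on every piece. If some wire is not optimal, its cost exceeds $m_J+\opt(J)$, provided that $M$ is large enough for $J$. If all wires are optimal, we can translate the assignment so that it is based. The classes of the tuples $\tu z$ then form an assignment $\kappa$ of $J$, and the cost is at least $m_J$ plus the cost of $\kappa$.

Now let $J$ be as in Lemma~\ref{lem:nae}, and fix such an $M$. By (i), (ii) and (C1), we have $\opt(J^*)=m_J+\opt(J)$. For an instance $\Phi$ of $\CSP(\NAE)$, take one copy of $J^*$ for every clause. The copies share $\tu c$ and the tuples for $\tu u$. Their tuples for $z_1,z_2,z_3$ are identified according to the variables of the clause. We claim that $\Phi$ is satisfiable if, and only if, some assignment in $A$ is optimal on every copy.

If $\Phi$ is satisfiable, then Lemma~\ref{lem:nae} gives an assignment of the corresponding sum of copies of $J$ that is optimal on each copy. Apply (i) to this sum, and map the result to $A$.

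Conversely, suppose that some assignment in $A$ is optimal on every copy. By (C1), so is some injective assignment in $C$. It is injective on every piece, even if a clause repeats a variable, because no piece contains two of the tuples $\tu z$. By (ii), after one translation it induces an optimal assignment of each copy of $J$. After a further translation by an element of $G_c$, we have $\tu u=(K_0,\dots,K_n)$. Lemma~\ref{lem:nae} now gives a satisfying assignment of $\Phi$. This proves the claim.

Let $\sD$ be the structure whose elements are the pairs $(e,a)$, where $e$ is an assignment in $A$ of the shared variables and $a\in A^m$. Its relation consists of the triples $((e,a_1),(e,a_2),(e,a_3))$ such that $e,a_1,a_2,a_3$ extend to an optimal assignment of $J^*$. This is a pp-power of $\Opt(\sA)$. By the claim, a finite connected structure maps homomorphically to $\sD$ if, and only if, it maps to $\NAE$. Hence $\NAE$ maps to $\sD$, and by compactness $\sD$ maps to $\NAE$.
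\end{proof}

\section{Resilience of Database Queries}\label{sect:res}

A database is a finite relational structure whose facts have positive integer multiplicities. Deleting a fact costs its multiplicity. A conjunctive query is an existentially quantified, non-empty conjunction of relational atoms without constants. Its \emph{canonical database} has these atoms as facts, and the query is \emph{connected} if this database is. The translation into $\MinCSP$ and the reduction to connected queries below follow~\cite{BSL}.

\begin{proof}[Proof of Theorem~\ref{thm:res}]
The problem is clearly in NP. First let $\mu$ be a union of connected conjunctive queries. By the theorem of Cherlin, Shelah and Shi~\cite{CSS}, in the form used in~\cite{BSL}, there is an $\omega$-categorical structure $\sB_\mu$ to which a finite structure maps homomorphically if, and only if, it does not satisfy $\mu$. So the resilience of a database is its optimum as an instance of $\MinCSP(\sB_\mu)$, with multiplicities as weights. Theorems~\ref{thm:min} and~\ref{thm:main} apply.

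An arbitrary union $\mu$ is equivalent, by distributivity, to a conjunction $\mu_1\wedge\dots\wedge\mu_r$ of unions of connected queries. We may assume that no $\mu_j$ implies another $\mu_i$. The resilience for $\mu$ is the minimum of the resiliences for the $\mu_i$. So it is in P if all of these are.

Otherwise, resilience is NP-hard for some $\mu_i$. For each $j\ne i$, some disjunct of $\mu_j$ has a canonical database that does not satisfy $\mu_i$. Add disjoint copies of these databases to a given input, with multiplicities larger than the total multiplicity of the input. The resilience for $\mu_i$ is unchanged, because its disjuncts are connected. The resilience for every other $\mu_j$ now exceeds it. This reduces the problem for $\mu_i$ to the problem for $\mu$.
\end{proof}

\end{document}
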